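\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{corollaryalph}[theoremalph]{Corollary}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\U{{\mathcal U}}
\def\Leb{{\rm Leb}}
\def\e{\varepsilon}

\begin{document}

\title[Smooth density of hyperbolic physical measures]{Smooth density of hyperbolic physical measures for conservative partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Pesin's density conjecture, in the $C^\infty$ topology, for stably ergodic volume preserving partially hyperbolic diffeomorphisms whose two strong bundles have dimension at least two. Every such map is a $C^\infty$ limit of maps with no zero Lyapunov exponent. The center may have any dimension, and no bunching, pinching, integrability or finer dominated splitting is assumed. The conclusion also holds for arbitrary strong bundles when the center has dimension at most two, and hence on every manifold of dimension at most four.
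\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d$ with a smooth probability volume $\Leb$. An invariant measure of a diffeomorphism is \emph{physical} if it describes the time averages of a set of points of positive volume. A diffeomorphism is \emph{partially hyperbolic} if it has a dominated splitting
$$TM=E^u\oplus E^c\oplus E^s$$
with $E^u$ uniformly expanded and $E^s$ uniformly contracted. The dimensions $d_u,d_c,d_s$ of these bundles are assumed to be positive.

Much of the theory of physical measures for these maps starts from the assumption that the center Lyapunov exponents do not vanish. This is so for mostly contracting and mostly expanding centers \cite{BV,ABV}. It is so for the mixed centers of Mi and Cao \cite{MC}, who identify the supports of physical measures with homoclinic classes and deduce statistical stability, and for the recent extension \cite{CM}. The basic question left by this theory is whether a small smooth perturbation can always remove the zero exponents.

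For an ergodic volume preserving map the physical measure is $\Leb$, and the question is Pesin's conjecture on the density of nonuniform hyperbolicity \cite{P,PC}. Some hypothesis is needed to remove zero exponents almost everywhere, because KAM tori persist in high regularity. In this paper the hypothesis is partial hyperbolicity.

Call a volume preserving $C^\infty$ diffeomorphism \emph{stably ergodic} if, for some finite $r\ge2$, all volume preserving $C^r$ diffeomorphisms that are $C^r$-close to it are ergodic. Call an ergodic volume preserving map \emph{nonuniformly hyperbolic} if none of its Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$ is zero.

\begin{theoremalph}\label{A}
Let $f$ be a stably ergodic, volume preserving, partially hyperbolic $C^\infty$ diffeomorphism. Assume that
$$\min\{d_u,d_s\}\ge2\qquad\text{or}\qquad d_c\le2 .$$
Then $f$ is a $C^\infty$ limit of ergodic, nonuniformly hyperbolic, volume preserving $C^\infty$ diffeomorphisms.
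\end{theoremalph}

In the other dimensions one inequality between exponents suffices. Let $\Lambda^u$ and $-\Lambda^s$ be the sums of the exponents along $E^u$ and $E^s$, and put $\Lambda=\max\{\Lambda^u,\Lambda^s\}$.

\begin{theoremalph}\label{B}
The conclusion of Theorem \ref{A} holds with no restriction on the dimensions if
\begin{equation}\label{half}
2|\lambda|<\Lambda\quad\text{for every center exponent $\lambda$ of $f$.}
\end{equation}
\end{theoremalph}

Theorem \ref{A} covers every partially hyperbolic splitting when $d\le4$. The theorems of Pesin \cite{P} and Katok \cite{Ka} on hyperbolic measures then give the following description, whose last part is the one obtained in \cite{MC} for mixed centers.

\begin{corollaryalph}\label{C}
If $\dim M\le4$, a $C^\infty$-dense subset of the stably ergodic partially hyperbolic diffeomorphisms consists of maps $g$ whose physical measure is hyperbolic and Bernoulli up to a period. Each has a hyperbolic periodic point $p$ with
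$$M=\overline{W^u({\rm Orb}(p,g))}=H(p,g).$$
The same holds in all cases covered by Theorems \ref{A} and \ref{B}.
\end{corollaryalph}

Stable ergodicity is $C^1$-dense among conservative partially hyperbolic maps \cite{ACW21}. Its $C^r$-density follows from announcements of Feng--Zhu and of Burns, F.~Rodriguez Hertz, J.~Rodriguez Hertz, Ures and Wilkinson, as reported in \cite{RH}. These would remove that hypothesis from Theorem \ref{A} and Corollary \ref{C}. They are not used here.

The closest earlier results are the following.
\begin{itemize}
\item Shub and Wilkinson \cite{SW} removed a zero exponent by twisting the center with a strong direction. Ruelle \cite{Ru} and Dolgopyat \cite{D} computed the effect of smooth perturbations to second order, near particular maps with isometric center.
\smallskip
\item In the $C^1$ topology, Baraviera and Bonatti \cite{BB} localized this twist. The $C^1$ version of our conclusion is due to Bochi, Fayad and Pujals \cite{BFP}; see also \cite{ACW16,RH}.
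\smallskip
\item In the $C^r$ topology, Marin \cite{Ma} and Liang--Marin--Yang \cite{LMY} obtained density of nonuniform hyperbolicity for accessible symplectic maps with two-dimensional center, under pinching and bunching. Obata and Poletti \cite{OP} treated skew products with area preserving fibers. These works use the invariance principle, which separates the extremal center exponents. Without a symmetry of the spectrum, separation does not keep an exponent away from zero.
\end{itemize}

We also use a localized twist. If it is $C^r$-small and has scale $\rho$, its effect on the exponents is about $\rho^{2r}$ per unit volume. Orbits that come back to the support could cause a much larger effect, and without domination inside $E^c$ the dependence on the derivative is singular. The proof handles these orbits in three steps.
\begin{itemize}
\item A random perturbation makes the exponents computable in finite time, with very high precision.
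\smallskip
\item Along a single orbit, the action of the twist on the points and on the center cocycle is reproduced exactly by a polynomial perturbation at a much larger scale. Averaging over such perturbations moves all derivatives onto a smooth density.
\smallskip
\item In a suitable anisotropic box, a return of depth $\ell$ multiplies the size of that polynomial by $e^{\ell}$ and has probability about $e^{-(2+\sigma)\ell}$, with $\sigma>0$. Thus returns do not contribute to the second variation.
\end{itemize}
Random smooth perturbations were used in this area by Tsujii \cite{T}, and perturbation by interpolation along orbits by Kaloshin and Hunt \cite{KH}.

The method does not reach the case where a strong bundle is a line, $d_c\ge3$, and \eqref{half} fails. We prove density and not openness, and we do not treat dissipative maps.

\smallskip
Section \ref{s2} collects preliminary facts, and Section \ref{s3} studies random perturbations. Section \ref{s4} chooses the support of the twist and estimates the returns to it. Section \ref{s5} contains the interpolation, and Section \ref{s6} the second variation. The main results are proved in Section \ref{s7}. Proposition \ref{hyper} is proved in Appendix \ref{app}.

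\section{Preliminary}\label{s2}

All diffeomorphisms below preserve $\Leb$. We fix $r\ge3$ and a $C^r$-open set $\U$ of ergodic partially hyperbolic maps around a smooth map $f_0$. It is taken small enough to be bounded and to have a common adapted metric and common narrow invariant cone fields. We use a finite atlas in which $\Leb$ has constant density. The letters $C,c$ denote positive constants.

\subsection{Recurrence}
We use the standard properties of strong foliations (see \cite{BDV}), which hold uniformly in $\U$ and also for sequences of maps in $\U$. Let $J^u$ be the unstable Jacobian and $\delta_0$ a small constant. By bounded distortion, the points of an unstable plaque that follow one of its points $x$ within $\delta_0$ for $n$ steps have leaf measure at most $C/J^ug^n(x)$. By absolute continuity, if $E$ meets every unstable plaque of radius $\delta$ in leaf measure at most $\alpha$, then
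\begin{equation}\label{ac}
\Leb(E)\le C_\delta\,\alpha\,\Leb\Big(\bigcup_{x\in E}W^u_\delta(x)\Big).
\end{equation}

\begin{lemma}\label{rec}
If $F$ is a nonempty composition of maps in $\U$, then $\Leb\{x:d(Fx,x)\le\delta\}\le C\delta$.
\end{lemma}

\begin{proof}
The map $F^{-1}$ contracts unstable plaques. So the points $y$ of a plaque with $d(F^{-1}y,y)\le\delta$ form a set of diameter at most $C\delta$. Apply \eqref{ac}.
\end{proof}

Call a time interval $I$ a \emph{repetition} for $x$ if some translate $I-h$ lies entirely to the left of $I$ and $d(g^jx,g^{j-h}x)\le\delta_0/5$ for $j\in I$. Its \emph{weight} is the logarithm of the unstable Jacobian of the orbit along $I$.

\begin{lemma}\label{rep}
Let $g\in\U$. The points having at most $K$ disjoint repetitions of total weight at least $s$, all lying in $[-n,n]$ together with their translates, have volume at most $C_Kn^{4K}e^{-s}$.
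\end{lemma}

\begin{proof}
Fix the intervals, the translations and the integer parts of the weights. There are at most $C_Kn^{4K}$ choices. Let $I$ be the last interval and $s_I$ its weight. Consider a plaque of radius $\delta=\delta_0/(20K)$ at the initial time of $I$.

Moving inside this plaque displaces earlier iterates by at most $2\delta$. Hence its points that satisfy the conditions stay $\delta_0$-close to one another during $I$, and have leaf measure at most $Ce^{-s_I}$. The conditions on the other intervals extend to the whole plaque, if the tolerance is raised by $4\delta$ and the weights are lowered by a constant. Apply \eqref{ac} and induct.
\end{proof}

\subsection{The center cocycle}
For $0\le j\le d_c$ put
$$L_j[a,b](x)=\log\big\|\wedge^jDg^{b-a}|_{E^c(g^ax)}\big\|,$$
with the Hilbert--Schmidt norm. Then $\frac1n\int L_j[0,n]$ tends to the sum $\Sigma_j(g)$ of the $j$ largest center exponents. The \emph{defect} of a triple $a\le b\le a'$ is
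$$\max_j\big(L_j[a,b]+L_j[b,a']-L_j[a,a']\big)\ge0,$$
and $D_n(x)$ is the largest defect of a triple in $[-n,n]$.

For $0<j<d_c$, the \emph{gap} $G_j[a,b]\ge0$ is the logarithm of the ratio of the $j$-th to the $(j+1)$-th singular value of $Dg^{b-a}|_{E^c}$. It equals $2L_j-L_{j-1}-L_{j+1}$ up to a constant, so it is additive up to $2D_n+C$.

If $-n\le a\le b\le b'\le a'\le n$, then
\begin{equation}\label{ap}
\big|L_j[a,a']-L_j[a,b']-L_j[b,a']+L_j[b,b']\big|\le Ce^{2D_n-G_j[b,b']}
\end{equation}
whenever the right side is small. Indeed, the left side vanishes when the middle factor has rank one, and that factor has rank one up to a relative error $Ce^{-G_j}$. This is the basic step of the avalanche principle \cite{GS}. For $j=0$ and $j=d_c$ the left side is zero.

Suppose $V$ is an invariant family of planes along an orbit segment, $\delta$-close to $E^c$ at times $a$ and $b$. Computing $L_j[a,b]$ with $V$ changes it by $O(\delta)$, since projection along $E^u\oplus E^s$ conjugates the two cocycles.

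\subsection{Kergin interpolation}
Given $n$ points of a ball in $\RR^d$, with repetitions allowed, the Kergin operator \cite{Ke,Mi} is a linear projection from $C^{n-1}$ onto the polynomials of degree less than $n$. It has the following properties.
\begin{itemize}
\item It preserves the values at the points, and the first derivatives at any point listed twice.
\item It is given by integrals of derivatives over simplices spanned by the points. So it is uniformly bounded, and each derivative with respect to the points costs one more derivative of the function.
\item It sends a function of $\xi\cdot x$ to a polynomial in $\xi\cdot x$.
\end{itemize}
A divergence free field on a ball is a superposition of waves $ve^{i\xi\cdot x}$ with $v\perp\xi$. Hence its Kergin interpolant is divergence free. To \emph{cut off} a divergence free field will mean to multiply a potential of it by a bump function.

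\section{Random perturbations}\label{s3}

For each $j\ge j_0$, choose chart balls of radius $2^{-j}$ whose concentric quarter balls cover $M$. Divide them into a bounded number of disjoint families. Put $a_j=2^{-(r+2)j}$.

In each ball, with center $z$, take a diffeomorphism supported in the ball and equal to $x\mapsto z+U(x-z)+\xi$ on the half ball. Here $U$ is uniform in the $a_j$-neighborhood of the identity in $SL(d,\RR)$, and $\xi/a_j$ has a fixed compactly supported Lipschitz density. All choices are independent. Cutting off affine fields produces such maps at $C^k$-distance at most $C_k2^{jk}a_j$ from the identity.

Let $H$ be the composition of all these maps, family by family, with smaller balls acting first. It converges in $C^r$. The maps acting before a given ball of radius $2^{-j}$ move points by $O(a_j)$.

Fix $j_0$ large, and a $C^r$-open neighborhood $\mathcal P$ of the identity among smooth maps, so that
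$$g=f_0\circ H\circ\pi\in\U\qquad\text{for all }\pi\in\mathcal P .$$
The estimates of this section are uniform in $\pi$.

\begin{lemma}\label{defect}
$(\PP\times\Leb)\{D_n>s\}\le Cn^4e^{-cs}$.
\end{lemma}

\begin{proof}
Consider one triple, and shift its middle time to $0$. By domination we may replace $\wedge^iDg|_{E^c}$ by $\wedge^{k}Dg$, with $k=d_u+i$, at the price of a constant. Given $x$ and $j$, choose a ball of radius $2^{-j}$ whose quarter contains $\pi(x)$. By Lemma \ref{rec}, outside a set of measure $Cn2^{-j}$ the orbit segment uses this ball at time $0$ only.

Condition on $x$ and on the other balls, and let $y$ be the position just after this ball acts. On the event above the product has the form $P(y)(\wedge^kU)P'$, where $P'$ is fixed and $P$ depends only on $y$. The pair $(U,y)$ has density at most $Ca_j^{-d^2-d}$.

Since $\wedge^k$ is irreducible, compactness shows that the polynomial $U\mapsto P(\wedge^kU)P'$ has supremum at least $c\|P\|\|P'\|$ on a fixed neighborhood of the identity. By the Remez inequality it is smaller than $Ce^{-s}\|P\|\|P'\|$ only on a set of measure $Ce^{-cs}$. So the defect exceeds $s$ with probability at most
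\begin{equation}\label{onetriple}
Cn2^{-j}+Ca_j^{-d^2-d}e^{-cs}.
\end{equation}
Take $j$ to be a small multiple of $s$, and sum over the triples.
\end{proof}

\begin{corollary}\label{transfer}
If every smooth map in $\U$ has a zero exponent, then so does $g$, almost surely.
\end{corollary}

\begin{proof}
Replace $a_j$ by $2^{-j^2}$ for $j>J$. This gives smooth random maps $g_J$ that converge to $g$. By \eqref{onetriple} with $j\approx c\sqrt s$, the mean defect of $(-n,0,n)$ is at most $C\log^2n$, uniformly in $J$. Summing over $n,2n,4n,\dots$ gives
$$\EE\Big|\frac1n\int L_i[0,n]-\Sigma_i\Big|\le\frac{C\log^2n}{n}$$
for $g$ and all $g_J$. Hence $\Sigma_i(g_J)\to\Sigma_i(g)$ in probability, for every $i$.
\end{proof}

\begin{proposition}\label{hyper}
There is $\beta\in(0,1/4)$ such that, for every $q$, the following holds with probability at least $1-C_q\alpha_0^q$. If $\Leb(A^\pm)\le\alpha\le\alpha_0$, then
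\begin{equation}\label{su}
\Leb\big\{x:\ W^s_{\delta_0}(x)\subset A^+,\ W^u_{\delta_0}(g^{-1}x)\subset A^-\big\}\le C\alpha^{1+\beta}.
\end{equation}
\end{proposition}

The proof is in Appendix \ref{app}. Call $g$ \emph{$(\alpha_0,n_0)$-regular} if it has this property and
$$\Leb\{D_{5n}>n^{1/4}\}\le e^{-n^{1/5}}\qquad\text{for all }n\ge n_0 .$$
By Lemma \ref{defect} and Proposition \ref{hyper}, regularity fails with probability at most $C_q(\alpha_0^q+n_0^{-q})$.

\begin{lemma}\label{gap}
Let $g$ be $(\alpha,n_0)$-regular, with $\alpha$ small and $e^{-n_0^{1/5}}\le\alpha^2$. Put $B_n=\{G_j[0,n]<\sqrt n\}$, and suppose that $\Leb(B_{n_0})\le\alpha$. Then
$$\Leb(B_{3^in_0})\le\alpha^{(1+\beta/2)^i},\qquad \Leb\{G_j[0,n]<\tfrac12\sqrt n\}\le2\alpha^{c(n/n_0)^c}$$
for all $i\ge0$ and $n\ge n_0$.
\end{lemma}

\begin{proof}
Suppose that $x\in B_{3n}$ and $D_{5n}(x)\le n^{1/4}$. Since $1.8>\sqrt3$, two of the three blocks of length $n$ have gap less than $0.9\sqrt n$. Let $x'$ be the iterate at the end of the earlier one.

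Moving $x'$ along its stable plaque changes each $L_i$ of the later block by $O(n^{1/3})$. To see this, discard the first $n^{1/3}$ steps. The remaining matrices change by at most $Ce^{-cn^{1/3}}$. When the product is expanded, each changed factor costs at most $Cne^{2n^{1/4}-cn^{1/3}}$ relative to the norm of the product. The same argument applies to the earlier block and the unstable plaque of $g^{-1}x'$.

So $x'$ lies in the set \eqref{su}, with $A^\pm$ iterates of $B_n$. If $\Leb(B_n)\le\alpha'\le\alpha$, it follows that
$$\Leb(B_{3n})\le C\alpha'^{\,1+\beta}+e^{-n^{1/5}}.$$
This gives the first estimate by induction. The second follows from the first, since gaps are nonnegative and nearly additive.
\end{proof}

\section{Windows and returns}\label{s4}

The main theorems reduce to the following statement, which is proved in Sections \ref{s4}--\ref{s6}.

\begin{theorem}\label{main}
Neither of the following situations can occur.
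\begin{enumerate}[\rm(I)]
\item $\Lambda^u=\Lambda^s$ for every smooth map in $\U$.
\item Every smooth map in $\U$ has a zero exponent, and every map in $\U$ with a zero exponent satisfies \eqref{half}. Moreover, throughout $\U$, either $d_s\ge2$ and $\Lambda^s\ne\Lambda^u$, or $d_u=d_s=1$ and $\Lambda^s>\Lambda^u$.
\end{enumerate}
\end{theorem}

We assume that one of them occurs, and choose a map $f$ as follows.

In situation (I), take $f=f_0$ and set
$$(k,k')=(0,d_c),\quad\gamma=1,\quad\kappa_+=\lambda_1,\quad\kappa_-=-\lambda_d,\quad\sigma=0.$$

In situation (II), consider the least multiplicity of the exponent zero that occurs with positive probability for some $\pi\in\mathcal P$. It is positive by Corollary \ref{transfer}. Let $f=f_0H\pi$ be a typical sample with this multiplicity, in the sense of Lemma \ref{finite} below. Write its zero exponents as $\lambda_{d_u+k+1},\dots,\lambda_{d_u+k'}$, and set $\gamma=1/2$. Choose $\kappa_+\ge\lambda_1$ and $\kappa_-\ge-\lambda_d$, both at most $\Lambda$ and larger than twice the modulus of each center exponent. One of them can be taken smaller than $\Lambda$, because $\lambda_1=-\lambda_d=\Lambda$ would give $\Lambda^u=\Lambda^s$.

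In both situations the center exponents lie in $(-\gamma\kappa_-,\gamma\kappa_+)$, and
\begin{equation}\label{budget}
\Lambda\Big(\frac1{\kappa_+}+\frac1{\kappa_-}\Big)\ge2+\sigma,
\end{equation}
where $0<\sigma\le1$ in situation (II). We write $L=L_{k'}-L_k$.

\medskip
\paragraph{\bf Fixed constants}
We choose a small rational $\eta$, then $K=\lceil(r+7)/\eta\rceil$, then a rational $\e\ll\eta/K$, and finally let an integer $m$ tend to infinity. The constants in $O(\eta m)$ and $O(\e m)$, and exponents written $c$, do not depend on $\eta,K,\e,m$. Factors depending only on $K$ are absorbed in $e^{\e m}$. A quantity is \emph{negligible} if it is $O(e^{-qm})$ for every $q$. Put
$$N=4\lceil e^{\e m}\rceil,\qquad \varrho=e^{-2\eta m},\qquad t_0=e^{-(r+3)m}.$$

\subsection{The local perturbations}
Fix a family of disjoint chart balls of radius $\varrho$ that fill a definite proportion of $M$. We call them \emph{cells}. Rescale a cell to the unit ball, and choose $K+1$ disjoint closed concentric annuli between the radii $1/2$ and $1$.

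A parameter $\theta=(\theta_0',\dots,\theta_K')$ is a list of divergence free polynomial fields of degree less than $2K$. Cut off $\theta'_a$ in the interior of the $a$-th annulus, add the results, and multiply by $\varrho^{r+2}$. Let $h_\theta$ be the time-one map of this field. For $|\theta|\le3$ it tends to the identity in $C^r$ as $m\to\infty$.

Fix a nonzero smooth function $\zeta$ supported in $[-\frac12,\frac12]^d$, and put $X_0=\partial_2\zeta\,\partial_1-\partial_1\zeta\,\partial_2$. A \emph{twist} is the image $X$ of $X_0$ under an affine map into a cell. We require the coefficients of this map to lie in $e^{-Cm}\ZZ$, with $C$ large depending on $\U$, and the inverse of its linear part to have norm at most $e^{(1+1/r)m}$. There are $e^{O(m)}$ twists. If $\varphi_t$ is the flow of $X$, we put
$$g_{\theta,t}=f\circ h_\theta\circ\varphi_t,\qquad g_\theta=g_{\theta,0},\qquad |t|\le t_0 .$$
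These maps tend to $f$ in $C^r$ and agree with $f$ outside the cell.

\begin{lemma}\label{finite}
In situation {\rm(II)}, $f$ can be chosen so that the following holds for all large $m$, all cells, all twists and $t\in\{0,\pm t_0\}$. Outside a set of $\theta$ of negligible measure, $g_{\theta,t}$ satisfies:
\begin{enumerate}[\rm(a)]
\item $\int(L[0,N+1]-L[0,N])\,d\Leb$ is negligible.
\item Outside a set of negligible volume, $D_{5N}\le N^{1/4}$, and $G_j\ge\sqrt N/4$ on all intervals of length $N/4$ in $[-5N,5N]$, for $j\in\{k,k'\}\setminus\{0,d_c\}$.
\end{enumerate}
Moreover, for $t=0$ and $s\le m$,
\begin{enumerate}[\rm(c)]
\item $(d\theta\times\Leb)\{D_{5N}>s\}\le e^{O(\eta m)-cs}$.
\end{enumerate}
In situation {\rm(I)} the integral in {\rm(a)} is zero for all $\theta$.
\end{lemma}

\begin{proof}
The last assertion holds because that integral is $\Lambda^s-\Lambda^u$.

In situation (II), let $\alpha=e^{-\eta m}$, and let $n_0$ be a power of $3$ comparable to $\sqrt N$. The maps $\pi h_\theta\varphi_t$ lie in $\mathcal P$ and come from $e^{O(m)}$ families that do not depend on $H$. By Fubini's theorem and the Borel--Cantelli lemma, the following hold almost surely, for all rational $\eta,\e$:
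\begin{itemize}
\item $f$ is regular with some constants, and (c) holds;
\item $g_{\theta,t}$ is $(\alpha,n_0)$-regular outside a negligible set of $\theta$;
\item $g_{\theta,t}$ has at least $k'-k$ zero exponents for almost every $\theta$.
\end{itemize}
The last point uses the minimality of $k'-k$. Fix such $f$ and $g=g_{\theta,t}$.

The spectrum of $f$ has gaps at $k$ and $k'$, so $\Leb(B_n)\to0$ for $f$. By Lemma \ref{gap}, $\Leb(B_{n_0})$ is negligible for $f$. The orbits of length $n_0$ under $f$ and $g$ coincide outside a set of volume $Cn_0\varrho^d$, even with a margin of $n_0$ steps on each side. Thus $\Leb(B_{n_0})\le\alpha$ for $g$, after lowering the threshold $\sqrt{n_0}$ by $1$, which does not affect the proof of Lemma \ref{gap}. That lemma gives (b).

By \eqref{ap} and Lemma \ref{gap}, the second differences of $n\mapsto\int L[0,n]$ have a negligible sum over $n\ge N$. So the integral in (a) equals $\Sigma_{k'}(g)-\Sigma_k(g)$ up to a negligible error.

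Finally, summing defects as in Corollary \ref{transfer} gives, for every $j$,
$$\Sigma_j(g)=\frac1{n_0}\int L_j[0,n_0]+o(1)=\Sigma_j(f)+o(1).$$
The nonzero exponents of $f$ therefore stay nonzero for $g$. The other $k'-k$ exponents of $g$ must all vanish, and $\Sigma_{k'}(g)=\Sigma_k(g)$.
\end{proof}

\subsection{Windows}
Let $\Gamma$ be a compact set of volume close to one on which the Oseledets splitting of $f$ is continuous and the Oseledets limits, including those for angles, are uniform. Let $|\theta_0|\le1$, and let $z$ lie in the central quarter of a cell. Put $z_j=f^jz$ for $j\le0$ and $z_j=f^jh_{\theta_0}z$ for $j>0$.

Call $(\theta_0,z)$ \emph{admissible} if $z$ and $h_{\theta_0}z$ lie in $\Gamma$, and the points $z_j$, $-m/\kappa_-\le j\le m/\kappa_+$, are at least $m^{-3}$ apart. Apply Lemma \ref{rec}, letting $h_{\theta_0}$ act in all cells at time $0$. It shows that the separation fails on a set of volume $O(1/m)$. We can therefore fix one cell whose admissible pairs have measure at least $e^{-O(\eta m)}$.

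For an admissible pair, intersect the Oseledets flag given by the past of $z$ with the pullback of the flag given by the future of $h_{\theta_0}z$. These flags are uniformly transverse. We obtain affine coordinates centered at $z$, of bounded distortion, in which
\begin{equation}\label{reg}
|Dg_{\theta_0}^j(z)v|=e^{O(\e m)}\max_ie^{\lambda_ij}|v_i|,\qquad -m/\kappa_-\le j\le m/\kappa_+ .
\end{equation}
We speak of unstable, center and stable coordinates. Set $R=e^{C_0\e m}$ with $C_0$ large, and define
\begin{gather*}
\nu_i^\pm=\max\{\gamma,\pm\lambda_i/\kappa_\pm\},\qquad \nu_i=\max\{\nu_i^+,\nu_i^-\},\qquad \|v\|^\pm_\ell=R\max_ie^{\nu_i^\pm\ell}|v_i|,\\
\|v\|_\ell=\max\{\|v\|_\ell^+,\|v\|_\ell^-\},\qquad \|v\|'_\ell=\max\{\|v\|_\ell^+,\|v\|_{\vartheta\ell}^-\}.
\end{gather*}
Here $\vartheta=0$, except in situation (II) with $d_u=d_s=1$. In that case $\nu_d=1$ and we take $\vartheta=\nu_1$, so that $\|\cdot\|'_\ell$ gives the two strong coordinates the same weight.

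All weights lie in $[1/2,1]$, and the center weights equal $\gamma$. In particular,
\begin{equation}\label{quad}
\text{a bilinear map of Euclidean norm $1$ has norm $\le C/R$ in each of these norms.}
\end{equation}

Let $Q(\ell)$ be the unit ball of $\|\cdot\|_\ell$, and call $[-\ell/\kappa_-,\ell/\kappa_+]$ the \emph{window of depth $\ell$}. Put $q_\theta=h_{\theta_0}^{-1}h_\theta$ and
$$\Omega=\big\{|\theta|\le3:\ \|q_\theta(0)\|'_m\le3e^{-\eta m},\ \|Dq_\theta(0)-{\rm Id}\|'_m\le3e^{-\eta m}\big\}.$$

\begin{lemma}\label{window}
Let $\theta\in\Omega$, $g=g_{\theta,t}$, $\eta m\le\ell\le m$ and $x\in Q(\ell)$.
\begin{enumerate}[\rm(1)]
\item In the window of depth $\ell$ we have $d(g^jx,z_j)\le e^{-\e m}$. The logarithms of the unstable and stable Jacobians along it equal $\Lambda^u$ and $-\Lambda^s$ times its length, up to $O(\e m)$.
\item For $\ell=m$ and $t=0$, the norms $\|\cdot\|_m$ and $\|\cdot\|'_m$ are determined by $(\theta,x)$, up to a factor $e^{O(\e m)}$.
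\item Push a plane in the $u$- or $cu$-cone from the start of the window to $x$, or pull a plane in the $s$- or $cs$-cone from its end to $x$. The result has slope $o(1)$ over the corresponding coordinate plane, for $\|\cdot\|_\ell$. In the second case this also holds for $\|\cdot\|'_\ell$.
\item A plane at $x$ of slope at most $1$ over the unstable coordinates, for $\|\cdot\|'_\ell$, lies in the $u$-cone at the end of the window.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{quad} and the definition of $\Omega$, the map $q_\theta\varphi_t$ is $o(1)$-close to the identity in $C^1$ on $Q(\ell)$, for $\|\cdot\|'_\ell$. For its linear part, interpolate between $\ell=0$ and $\ell=m$.

By \eqref{reg}, the vectors $e^{-\lambda_ij}Dg_{\theta_0}^j\partial_i$ form a basis at $z_j$ with distortion $e^{O(\e m)}$. For $0\le j\le n=\lfloor\ell/\kappa_+\rfloor$, use the norm $\|\cdot\|^+_{\ell-\kappa_+j}$ in this basis. In normalized coordinates, each step of $g_{\theta_0}$ has diagonal linear part with entries
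$$e^{\min\{0,\lambda_i-\gamma\kappa_+\}}\le1 .$$
By \eqref{quad}, its nonlinear part has $C^1$-norm at most $R^{-1/2}$ on the ball of radius $3$. Thus the orbit stays in these balls. It does not come back to the cell, since the points $z_j$ are separated. The past is treated in the same way, and (1) follows.

The entries equal $1$ on the coordinates with $\nu_i^+>\gamma$. Hence
$$\|v\|^+_\ell=e^{O(\e m)}\max\{e^{\gamma\ell}|v|,|Dg_{\theta_0}^nv|\}$$
at $q_\theta x$, and there is a similar formula for $\|v\|_\ell^-$ at $x$. Replacing $\|v\|_m^+$ by $\|Dq_\theta v\|_m^+$ changes $\|v\|_m$ and $\|v\|'_m$ by bounded factors. This gives (2).

The diagonal entries have fixed gaps between the unstable, center and stable groups. So slopes contract by $e^{-c\ell}$ across the window, up to an error $CR^{-1/2}$. At its ends, planes in the cones have slope at most $e^{O(\e m)}$. This proves (4), and (3) for the norms $\|\cdot\|^\pm_\ell$. Passing to $\|\cdot\|'_\ell$ for the future planes, or to $\|\cdot\|_\ell$ for all of them, only increases weights in the domain of each graph. So it does not increase the slopes.
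\end{proof}

\subsection{Choice of the support}
Put $\delta=e^{-(C_1+1)\eta m}$ and $Q=\delta Q(m)$. Here $C_1$ is the constant of Lemma \ref{absorb} below, which does not depend on $\delta$. Let $\overline\PP$ be normalized Lebesgue measure on $\Omega\times Q$, and $\overline\EE$ its expectation. They always refer to the maps $g_\theta$.

For $x\in Q$, a \emph{visit} is a time $|j|\le4N$ at which the orbit lies in the cell. Its \emph{depth} is the largest integer $\ell\le m$ with $g^jx\in Q(\ell)$. Every depth is at least $\eta m$. Let $S$ be the sum of the depths of the visits other than $j=0$.

\begin{proposition}\label{returns}
There is an admissible pair such that
\begin{equation}\label{ret}
\overline\PP\{S\ge s\}\le e^{O(\eta m)-(2+\sigma)s}\qquad(s\le(r+4)m)
\end{equation}
and, in situation {\rm(II)},
\begin{equation}\label{def}
\overline\PP\{D_{5N}>s\}\le e^{O(\eta m)-cs}\qquad(s\le m).
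\end{equation}
\end{proposition}

\begin{proof}
Suppose $\Lambda=\Lambda^u$; otherwise use repetitions for the inverse map. If $S\ge s$, select at most $K$ visits, including $0$, whose depths add up to at least $m+s$. Their windows are disjoint, by Lemma \ref{window}(1) and the separation of the $z_j$.

To each selected visit except the earliest, assign the minimum of its depth and the largest depth of an earlier selected visit. Its window of the assigned depth is a repetition. The assigned depths add up to the sum of all the depths minus the largest one, hence to at least $s$. By \eqref{budget}, these repetitions have total weight at least $(2+\sigma)s-\eta m$.

By Lemma \ref{rep}, the event $\{S\ge s\}$ is thus contained in a set of pairs $(\theta,x)$ of measure at most $e^{2\eta m-(2+\sigma)s}$. This set does not depend on $(\theta_0,z)$. The same is true of the set in Lemma \ref{finite}(c). By Markov's inequality, it suffices to show that the average of $\overline\PP$ over all admissible pairs has density at most $e^{O(\eta m)}$.

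Let $v$ be the Haar measure of the set of $(\xi,U)\in\RR^d\times SL(d,\RR)$ with $\|\xi\|'_m\le1$, $\|U-{\rm Id}\|'_m\le1$ and $|U-{\rm Id}|\le1/2$. The $1$-jet of $q_\theta$ at $z$ is a submersion in $\theta$, and also in $\theta_0$, with distortion $e^{O(\eta m)}$. Hence $\Omega$ has measure $e^{O(\eta m)}v$. Up to constants, $v$ and $\Leb(Q)$ are the same for all admissible pairs.

Now fix $(\theta,x)$. By Lemma \ref{window}(2), all pairs with $(\theta,x)\in\Omega\times Q$ have comparable norms. So $z$ is confined to a set of volume $e^{O(\eta m)}\Leb(Q)$. Given $z$, the parameter $\theta_0$ is confined to a set of measure $e^{O(\eta m)}v$. This is the required bound.
\end{proof}

Fix this pair. Let $x_*$ be the $(k+1)$-th center coordinate and $y_1$ a stable coordinate. Let $X$ be the image of $X_0$ under the map from $[-1,1]^d$ onto $Q$ that rescales and permutes coordinates, sending the first two axes to those of $x_*$ and $y_1$. A change of order $e^{-(C-2)m}$ in the basis and in the center of $X$ makes $X$ a twist, and affects none of the estimates above.

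\section{Interpolation along an orbit}\label{s5}

In situation (II), choose a coordinate $y_2\ne y_1$. It is stable if $d_s\ge2$, and it is the unstable coordinate otherwise. Call a field \emph{special} if it is divergence free and has components only along $x_*,y_1,y_2$. Special fields can be cut off within this class, by using a vector potential in these three variables.

Write $x=(x^c,w)$, where $x^c$ are the center coordinates. Give them \emph{order} $1$, and give the coordinates $w$ order $2$. A \emph{node} is a point $a$ with a plane $V$ that is a graph over the center coordinates. Two fields \emph{match} at it if they have the same value at $a$ and the same derivative along $V$.

\begin{lemma}\label{interp}
Consider $n\le K$ nodes with bounded positions and slopes, and a special field $Z$ with bounded support. There is a special polynomial field $Y$ that matches $Z$ at the nodes, each of whose monomials $x^\alpha\partial_i$ satisfies
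\begin{equation}\label{rate}
\alpha\cdot\nu-\nu_i\le n-1 .
\end{equation}
Its coefficients, and their first two derivatives with respect to the nodes, are bounded by $C_K\|Z\|_{C^{4n+10}}$.
\end{lemma}

\begin{proof}
Let $w=\tau_l(x^c)$ be the affine plane of the $l$-th node $a_l$. Let $J_l$ be the ideal of smooth functions generated by the components of $w-\tau_l(x^c)$ and the quadratic monomials in $x^c-a_l^c$. Its elements vanish at $a_l$, together with their derivatives along $V_l$.

Taylor's formula writes any function as an affine function of $x^c$ plus a combination of these generators, with the loss of two derivatives. Apply this to the coefficients, one node after another. We get a linear operator $\mathcal I$ such that $\mathcal I\phi$ is a polynomial of order at most $2n-1$ and
$$\phi-\mathcal I\phi\in J_1\cdots J_n .$$
If $\phi$ is constant along a vector $v$ of the $(y_1,y_2)$-plane, we carry this out in the quotient by $v$. Then $\mathcal I\phi$ and all the coefficients are constant along $v$.

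By Fourier transform in $(y_1,y_2)$, the field $Z$ is a superposition of special fields, each constant along a unit vector $v$ of that plane. It suffices to treat one of them. Write it as $Z'+\phi v$, where $Z'$ has no $v$-component, so that ${\rm div}\,Z'=0$. By the Leibniz rule,
$$P:={\rm div}\,\mathcal IZ'={\rm div}(\mathcal IZ'-Z')=\sum_lP_l,\qquad P_l\in\prod_{l'\ne l}J_{l'} .$$
Here $P$ is a polynomial of order at most $2n-2$, and each $P_l$ is constant along $v$. Let $y$ be the coordinate along $v$, and $\tau_l^y$ the corresponding component of $\tau_l$. Put
$$Y=\mathcal IZ'+\Big(\mathcal I\Big[\phi+\sum_lP_l\tau_l^y\Big]-Py\Big)v .$$
Its divergence is $P-P=0$. It matches $Z$, because $\sum_lP_l(\tau_l^y-y)$ lies in every $J_{l'}$.

For any monomial, $\alpha\cdot\nu$ is at most half its order. So monomials of order at most $2n-1$ satisfy \eqref{rate}. The others come from $Pyv$. They have order $2n$ and point along some $y_i$. If such a monomial contains the variable $y_i$, removing that factor proves \eqref{rate}. If it does not, it is constant along $\partial_{y_i}$ and hence divergence free. We then replace it by its interpolant in the quotient by $\partial_{y_i}$, which is divergence free and has order at most $2n-1$.

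Every step is linear and smooth in the nodes, which gives the bounds.
\end{proof}

\paragraph{\bf Notation}
Put $A=e^S$ in situation (II), and $A=1+e^{S-m}$ in situation (I). Suppose there are $n$ visits. The \emph{size} of a family of divergence free fields $Y_t$ is the maximum, over $|t|\le t_0$ and $j\le2$, of
$$\|\partial_t^jY_t(0)\|'_m,\qquad\|\partial_t^jDY_t(0)\|'_m,$$
and the $C^{2n+5}$-norm of $\partial_t^jY_t$ on the cell rescaled to the unit ball.

\begin{proposition}\label{multi}
Let $a_0\in Q$, and let $a_1,\dots,a_{n-1}$ be points of the cell whose depths $\ell_l$ have sum $S\le(r+4)m$. In situation {\rm(II)}, let $V_l$ be planes of slope at most $1$ over the center coordinates for $\|\cdot\|_{\ell_l}$, where $\ell_0=m$.

There is a family $Y_t$ of size at most $e^{O(\eta m)}A$ whose flow $\psi_t$ satisfies $\psi_t(a_l)=\varphi_t(a_l)$. In situation {\rm(II)} it also satisfies $D\psi_t|_{V_l}=D\varphi_t|_{V_l}$. For fixed depths, it depends continuously on the nodes.
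\end{proposition}

\begin{proof}
Consider situation (II). By uniqueness for differential equations, it suffices that $Y_t$ match $X$ at the moving nodes $(\varphi_ta_l,D\varphi_tV_l)$. Arrange the depths in decreasing order, and break the list into groups wherever consecutive depths differ by at least $3$.

Apply Lemma \ref{interp} to $X$ and the first group, in coordinates normalized by $\|\cdot\|_m$. This group has at most $r+6$ nodes, so the polynomial has coefficients at most $\delta^{-O(1)}=e^{O(\eta m)}$. If the next depth is $\ell$, cut the polynomial off between $Q(\ell+\frac32)$ and $Q(\ell+1)$. The result matches $X$ at all the nodes. Interpolate it at the first two groups, in the norm $\|\cdot\|_\ell$, and continue in this way. Let $Y_t$ be the last polynomial.

By \eqref{rate}, lowering the depth of the norm by $h$ multiplies the coefficients of an interpolant at $n'$ nodes by at most $e^{(n'-1)h}$. Each cutoff and interpolation costs a factor $C_K$. So the coefficients of $Y_t$ in the norm $\|\cdot\|_{\eta m}$ are at most $e^{S+O(\eta m)}$. The nodes move with bounded speed in each norm used, so the same holds for two $t$-derivatives. Since the cell lies in $Q(\eta m)$, this bounds the norms on the cell.

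It remains to bound the $1$-jet for $\|\cdot\|'_m$. By \eqref{quad} we may do so at $\varphi_ta_0$. There the value is that of $X$. For the derivative, the Euclidean bound controls all entries except those from a coordinate of smaller weight to one of larger weight.
\begin{itemize}
\item If $d_s\ge2$, only unstable coordinates have weight above $1/2$ in $\|\cdot\|'_m$, and $Y_t$ has no unstable component.
\item If $d_u=d_s=1$, the entries in question go from the center to the two strong coordinates. They are controlled by the matching along $D\varphi_tV_0$, which has bounded slope.
\end{itemize}
Differentiating the matching conditions gives the same bounds for the $t$-derivatives.

In situation (I) the norms are isotropic. Run the same procedure with Kergin interpolation of the values only. At $n'$ points it has degree $n'-1$, so the growth factor is $e^{(n'-2)h}$. The final coefficients are at most $e^{S-m+O(\eta m)}$, and the value at $\varphi_ta_0$ is again that of $X$.
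\end{proof}

\section{The second variation}\label{s6}

Let $p(\theta)$ be the probability density proportional to the product of two fixed bump functions. The first is a function of $\theta$, equal to one on $|\theta|\le3/2$. The second is a function of $e^{\eta m}(q_\theta(0),Dq_\theta(0)-{\rm Id})$, in coordinates normalized by $\|\cdot\|'_m$, equal to one on the unit ball. Both vanish outside the balls of radius $2$. Let $\overline p$ be the uniform probability density on $\Omega$. The submersion property used in Proposition \ref{returns} gives $p\le e^{O(\eta m)}\overline p$.

\subsection{Moving a perturbation into the parameter}

\begin{lemma}\label{absorb}
There is a constant $C_1$ with the following property. Take $n\le K$ points of the cell, one of them in $Q(m)$. Let $Y_t$ have size at most $B$, where $t_0Be^{C_1\eta m}\le1$, and let $\psi_t$ be its flow. Choose an annulus containing none of the points.

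There are diffeomorphisms $\theta\mapsto\theta(t)$ such that $h_{\theta(t)}$ has the $1$-jet of $h_\theta\psi_t$ at the points enclosed by the annulus, and that of $h_\theta$ at the other points. The image $p_t$ of the density $p$ satisfies
$$p_t\le e^{C_1\eta m}\,\overline p,\qquad|\partial_tp_t|+|\partial_t^2p_t|\le e^{C_1\eta m}(B+B^2)\,\overline p,\qquad|\partial_tp_t|\le e^{C_1\eta m}B\,\overline p .$$
\end{lemma}

\begin{proof}
We vary only the polynomial attached to the chosen annulus, so the outer points are unaffected. Work in the rescaled cell. Let $\mathcal K$ be Kergin interpolation at the images under $h_\theta\psi_t$ of the inner points, each listed twice.

For $\dot\theta$ in the range of $\mathcal K$ on divergence free fields, put $Z(\dot\theta)=\partial_\theta h(\dot\theta)\circ h^{-1}$, evaluated at $\theta(t)$. On the inner ball it equals $\varrho^{r+2}\dot\theta$, up to a relative error $o(1)$ in each $C^j$-norm. So the equation
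$$\mathcal KZ(\dot\theta)=\mathcal K\big((h_\theta)_*Y_t\big),\qquad\theta(0)=\theta,$$
defines a differential equation for $\theta(t)$. The generators of $h_{\theta(t)}$ and $h_\theta\psi_t$ have equal $1$-jets along the moving points. Hence these maps have equal $1$-jets at the inner points.

The $j$-th $t$-derivatives of $\theta(t)$, of its inverse and of their Jacobians are at most $e^{O(\eta m)}(B+B^j)$, for $j=1,2$. This handles the first bump function.

For the second, fix $\theta(t)$ and let $a_0\in Q(m)$ be the given point. The maps $q_\theta$ and $q_{\theta(t)}\psi_t^{-1}$ have the same $1$-jet at $\psi_ta_0$. By the definition of size, the $t$-derivatives of the $1$-jet of the latter map obey the same bound in $\|\cdot\|'_m$. Taylor's formula and \eqref{quad} transfer this bound to the $1$-jet of $q_\theta$ at $0$. In particular $p_t$ is supported in $\Omega$, and the chain rule finishes the proof.
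\end{proof}

Let $g=g_{\theta,t}$, $x\in Q$ and $x_j=g^jx$, for $-4N\le j\le4N+1$. Let $F_j^u\subset F_j^{cu}$ be the forward images of the planes $E^u_f\subset E^u_f\oplus E^c_f$ at the first point. Let $F_j^s\subset F_j^{cs}$ be the backward images of the corresponding planes of $f$ at the last point. Put $V_j=F_j^{cu}\cap F_j^{cs}$. Since $g=f$ outside the cell, Lemma \ref{window}(3) applies to these planes at every visit, even if its window extends beyond the time range.

The \emph{data} of the orbit are $(x_j,V_j,Dg|_{V_j})_j$. For a bounded function $\Psi$ of the data, put
\begin{gather*}
I_t(\Psi)=\frac1{\Leb(Q)}\int\!\!\int_Q\Psi\ p(\theta)\,dx\,d\theta,\\
\Delta(\Psi)=t_0^{-2}\big(I_{t_0}(\Psi)+I_{-t_0}(\Psi)-2I_0(\Psi)\big).
\end{gather*}

From now on $L$ is computed with the planes $V_j$. For an interval $J$, let $\hat J$ be its enlargement by $N$ steps on each side, and $n(J)$ the number of $j\in\hat J$ with $x_j\in Q$. Define
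$$\Phi=\sum_{|J|=N+1,\ 0\in\hat J}\frac{L(J)}{n(J)}-\sum_{|J|=N,\ 0\in\hat J}\frac{L(J)}{n(J)},\qquad|\Phi|\le CN^2 .$$
In the integral of Lemma \ref{finite}(a), the orbits that avoid $Q$ during the enlarged interval contribute the same amount for all $t$, up to $O(e^{-cN})$. By invariance of volume, the other orbits contribute $\int_Q\Phi$, up to a similar error. As $p$, $t_0^{-1}$ and $\Leb(Q)^{-1}$ are $e^{O(m)}$, we conclude that
\begin{equation}\label{zero}
\Delta(\Phi)\to0\qquad\text{as }m\to\infty.
\end{equation}
We will contradict this.

\subsection{Orbits with returns}
Call the data \emph{tame} if $S\le(r+3-\sigma)m$ in situation (II), or $S\le(r+\frac72)m$ in situation (I). For tame data $t_0A\le e^{-cm}$, so Lemma \ref{absorb} applies to the family of Proposition \ref{multi}.

\begin{proposition}\label{cov}
In situation {\rm(II)}, if $\Psi$ is supported on tame data, then
$$|\Delta(\Psi)|\le e^{O(\eta m)}\,\overline\EE\big(|\Psi|A^2\big).$$
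In situation {\rm(I)}, if $E$ is a set of tame data defined by a condition on $S$, then $|\Delta(1_E)|+|\Delta(1_E\Phi)|\le e^{O(\eta m)}\,\overline\EE(1_EA^2)$.
\end{proposition}

\begin{proof}
Divide the data into pieces on which the visits, their depths and a free annulus are fixed. The boundaries of the pieces are null, since volume is invariant. It suffices to prove the identity \eqref{ident} below for continuous $\Psi$ supported inside one piece and one system of charts.

Consider situation (II). Given $\theta$ and $x_0$, the points $x_j$ and planes $V_j$ are the unique solution of
$$\mathcal E:=\big(x_{j+1}-g(x_j),\ V_{j+1}-Dg(x_j)V_j\big)_j=0$$
with the $V_j$ in the center cones, the first contained in $E^u_f\oplus E_f^c$ and the last in $E^c_f\oplus E_f^s$.

The Jacobian of the first group of equations in the points is $\pm1$. Linearizing the second group in the planes gives the cocycle on ${\rm Hom}(V_j,T_{x_j}M/V_j)$, with the two boundary conditions. Its determinant is that of the induced map from ${\rm Hom}(V,F^{cu}/V)$ at the first point to ${\rm Hom}(V,TM/F^{cs})$ at the last. Up to a function of the data, this equals $w^{d_c}$, where $w$ is the determinant of the derivative from $F^u$ at the first point to $TM/F^{cs}$ at the last.

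So $I_t(\Psi)$ is a limit of integrals in which $\theta$, the $x_j$ and the $V_j$ are independent variables. The integrand is $\Psi p$ times this Jacobian times an approximate identity evaluated at $\mathcal E$.

For fixed points and planes, take $Y_t$ from Proposition \ref{multi} and substitute $\theta(t)$ from Lemma \ref{absorb}. Then $g_{\theta,t}(x_j)=g_{\theta(t)}(x_j)$ and
$$Dg_{\theta,t}(x_j)=Dg_{\theta(t)}(x_j)B_j(t).$$
Here $B_j(t)=D\psi_t(x_j)^{-1}D\varphi_t(x_j)$ at the inner visits, and $B_j={\rm Id}$ otherwise. Since $B_j$ is the identity on $V_j$, neither $\mathcal E$ nor the data change. Passing to the limit gives
\begin{equation}\label{ident}
I_t(\Psi)=\frac1{\Leb(Q)}\int\!\!\int_Q\Psi\ p_t(\theta)\,\Big|\frac{w(B(t))}{w({\rm Id})}\Big|^{d_c}dx\,d\theta .
\end{equation}
On the right, $\Psi$ and $p_t$ are evaluated on the data of $g_\theta$, and $w(B)$ is computed after inserting the matrices $B_j$.

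Measure $B_j-{\rm Id}$ from $\|\cdot\|_m$ to $\|\cdot\|'_m$ at visits of depth $m$, and in the Euclidean norm at the others, where $X$ vanishes. By \eqref{quad} and the size bound, the $i$-th $t$-derivative of $B_j$ is at most $e^{O(\eta m)}A^i$, for $i=1,2$.

Suppose all these norms are below a small constant. By Lemma \ref{window}(3) and (4), the perturbed plane $F^u$ returns to the $u$-cone after each visit. Moreover each insertion multiplies its determinant modulo $F^{cs}$ by a factor in $[1/2,2]$. Thus $w(B)/w({\rm Id})$ is a polynomial of degree $O(K)$ with values in $[2^{-K},2^K]$ on a fixed ball. Its derivatives there are bounded by $C_K$. Differentiating the weight in \eqref{ident} twice proves the estimate.

In situation (I), make the same substitution with only the points as variables. There is no factor $w$, and $\Phi$ is now evaluated on the cocycle with the $B_j(t)$ inserted. Here $\Phi$ is a combination of logarithms of center determinants. By domination it is smooth in the $B_j$, with two derivatives bounded by $C_KN^2$. The norms are isotropic, so the estimate follows as before.
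\end{proof}

\subsection{The main term}
Call the data \emph{shallow} if $S\le C_2\eta m$, and let $\chi$ be the indicator of this condition. By \eqref{ret} and Proposition \ref{cov}, we can fix $C_2$, independently of $\eta$, so that the set $E$ of tame data that are not shallow satisfies
\begin{equation}\label{deep}
|\Delta(1_E)|+|\Delta(1_E\Phi)|\le e^{-\eta m}.
\end{equation}
Indeed, up to a factor $e^{O(\eta m)}$ that does not involve $C_2$, the expectation $\overline\EE(1_EA^2)$ is at most $e^{-\sigma C_2\eta m}$ in situation (II), and at most $e^{-2C_2\eta m}+e^{-2m}$ in situation (I).

\begin{proposition}\label{shallow}
We have $|\Delta(\chi)|\le Ce^{-\eta m}$ and $\Delta(\chi\Phi)\to-c_*$, where $c_*>0$ is the mean of $(\partial_1\partial_2\zeta)^2$ on $[-1,1]^d$.
\end{proposition}

\begin{proof}
\emph{Step 1: isolating time $0$.}
For shallow data all $n(J)$ equal $1$. Extend each interval $J$ of length $N$ by one step at the end farther from $0$, choosing the right end in case of a tie. Call the result $J^+$. Then
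$$\Phi=L[-N/2-1,N/2]+\sum_J\big(L(J^+)-L(J)\big).$$
Let $J_0$ consist of the $N/4$ steps of $J$ at that end, and let $J_0^+$ be its extension.

Identify $V_0$ with $\RR^{d_c}$ by the center coordinates. Do the same for $V_1$ after applying $Dg_{\theta_0}(z)^{-1}$. Let $T$ be the resulting matrix of $Dg:V_0\to V_1$, and $T_j$ its leading minor of order $j$. Using these coordinate norms at times $0$ and $1$, put
$$\Phi_1=\log\Big|\frac{T_{k'}}{T_k}\Big|+L[-N/2-1,0]+L[1,N/2]+\sum_J\big(L(J_0^+)-L(J_0)\big).$$
This is a function of the data. In situation (I) it equals $\Phi$ on shallow data. In situation (II) we claim that
\begin{equation}\label{rem}
\overline\EE\big(\chi|\Phi-\Phi_1|\big)\le e^{-cm}.
\end{equation}

The two sums over $J$ differ negligibly in mean, by \eqref{ap} and Lemma \ref{finite}(b). For the remaining terms, let $j\in\{k,k'\}\setminus\{0,d_c\}$.

The orbit of $x$ stays $e^{-m/4}$-close to that of $z$ for a fixed fraction of $m$ steps in each direction. So, for a small $c_0$ and $n=\lfloor c_0m\rfloor$, the cocycles on $F^{cu}/F^u$ over $[-n,0]$ and on $F^{cs}/F^s$ over $[1,n]$ are $e^{-cm}$-close to those of $z$. By \eqref{reg}, their $j$-th exterior powers have rank one up to a relative error $e^{-cm}$. The image of the first is the coordinate $j$-vector of the first $j$ center axes, and the covector of the second is dual to it.

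Apply \eqref{def} with $s$ a small multiple of $m$. Outside a set of $\overline\PP$-measure $e^{-cm}$, the same description then holds for the products over $[-N/2-1,0]$ and $[1,N/2]$. As $T$ is close to the identity, we get
$$L_j[-N/2-1,N/2]=L_j[-N/2-1,0]+\log|T_j|+L_j[1,N/2]+O(e^{-cm}).$$
For $j=0,d_c$ this is exact. This proves \eqref{rem}. For $\eta$ small, Proposition \ref{cov} now gives $\Delta(\chi(\Phi-\Phi_1))\to0$.

\smallskip
\emph{Step 2: removing the displacement.}
Let $\ell=\lceil C_2\eta m\rceil$. Let $Y_t$ be the constant field $X(\varphi_tx_0)$, cut off between $Q(\ell+2)$ and $Q(\ell+1)$. It vanishes near the other visits, of which there are at most $C_2$. Its norms on the cell are at most $e^{-m/2+O(\eta m)}$, so its size is at most $C\delta$.

Substitute $\theta(t)$ as in Proposition \ref{cov}, with only the points as variables. We obtain
$$I_t(\chi\Phi_1)=\frac1{\Leb(Q)}\int\!\!\int_Q\chi\,\Phi_1(t)\,p_t\,dx\,d\theta,$$
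and the same formula with $1$ in place of $\Phi_1$. Here $\Phi_1(t)$ is computed along the orbit of $g_\theta$, with $M_t=D\varphi_t(x)$ inserted at time $0$. By Lemma \ref{absorb} and the choice of $\delta$, the first two $t$-derivatives of $p_t$ are at most $Ce^{-\eta m}\overline p$. This proves the bound on $\Delta(\chi)$.

\smallskip
\emph{Step 3: the derivative at time $0$.}
Use coordinates normalized by $\|\cdot\|_m$. In them $M_t$ has bounded $t$-derivatives. The four unperturbed planes $F_0^\bullet$ are $o(1)$-close to the coordinate planes, and $V_0(t)=F_0^{cu}\cap M_t^{-1}F_0^{cs}$.

The past c'enter cocycle is the fixed cocycle on $F^{cu}/F^u$, and the future one is the fixed cocycle on $F^{cs}/F^s$. Only the norms induced on these quotients depend on $t$. At times $0$ and $1$ their $t$-derivatives are $o(1)$, because $F_0^u$ and $F_0^s$ have center components $o(1)$. At times $|j|\ge N/4$ they are negligible, by domination. Hence all terms of $\Phi_1(t)$ but the first have $t$-derivatives $o(1)$ in total.

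The field $X$ has components only along $x_*$ and the stable coordinate $y_1$. So $T$ equals the center block of $M_t$, up to $o(1)$ with two derivatives. This block differs from the identity only in its $(k+1)$-th row. Therefore $\partial_t\Phi_1$ is bounded, and
$$\partial_t^2\Phi_1=\partial_t^2\log(M_t)_{**}+o(1)=\partial_*(DX\cdot X)^*-(\partial_*X^*)^2+o(1),$$
where $*$ refers to the coordinate $x_*$.

The first term on the right has zero mean on $Q$, and the second has mean $-c_*$. By \eqref{ret}, $I_0(\chi)\to1$. The terms containing derivatives of $p_t$ are $O(N^2e^{-\eta m})$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $W$ be the set of data that are not tame. By \eqref{ret}, $I_0(1_W)\le t_0^2e^{-\eta m}$ for $\eta$ small. In situation (II) this uses $(2+\sigma)(r+3-\sigma)\ge2(r+3)+\sigma$.

Since $\Delta(1)=0$, estimate \eqref{deep} and Proposition \ref{shallow} give $|\Delta(1_W)|\le Ce^{-\eta m}$. By positivity, $I_{\pm t_0}(1_W)\le Ct_0^2e^{-\eta m}$. Hence $|\Delta(1_W\Phi)|\le CN^2e^{-\eta m}\to0$.

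Adding the contributions of the three kinds of data gives $\Delta(\Phi)\to-c_*$. This contradicts \eqref{zero}.
\end{proof}

\section{Proofs of the main results}\label{s7}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Let $r$ be large and let $\U$ be a small $C^r$ neighborhood of $f$ consisting of ergodic maps. We first check that every map in $\U$ with a zero exponent satisfies \eqref{half}.
\begin{itemize}
\item Suppose $d_u,d_s\ge2$. A positive center exponent is smaller than each unstable exponent, and so smaller than $\Lambda^u/2$. Negative center exponents are treated with $\Lambda^s$.
\item Suppose $d_c\le2$. There is at most one nonzero center exponent $\lambda$. If $\lambda>0$, volume preservation gives $\Lambda^s=\Lambda^u+\lambda>2\lambda$. The case $\lambda<0$ is symmetric.
\item In Theorem \ref{B}, condition \eqref{half} is open among ergodic maps. Indeed $\Lambda$ is continuous, and the largest modulus of a center exponent is upper semicontinuous.
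\end{itemize}

Since situation (I) cannot occur, some smooth map in $\U$ has $\Lambda^u\ne\Lambda^s$. Replace $\U$ by a neighborhood of that map on which the difference keeps its sign. After passing to inverses if necessary, either $d_s\ge2$, or $d_u=d_s=1$ and $\Lambda^s>\Lambda^u$.

Since situation (II) cannot occur, $\U$ contains a smooth map with no zero exponent. As $r$ and the neighborhood were arbitrary, the theorems follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
If $d\le4$, then $d_c\le2$, so Theorem \ref{A} applies. A smooth ergodic measure with nonzero exponents is Bernoulli up to a period \cite{P}. The support of a nonatomic ergodic hyperbolic measure lies in the homoclinic class of a hyperbolic periodic point \cite{Ka}. Here the support is $M$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{hyper}}\label{app}

\subsection*{Averaging along leaves}
Choose charts foliated by flat $d_u$-disks tangent to the unstable cones, and functions $\omega$ supported in them with $\sum\omega^2=1$. For $y=g^na$ put
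$$P_n^u\phi(y)=\sum_\omega\int\omega(a)\omega(a')\,\chi_0(y,g^na')\sqrt{J_n(a)J_n(a')}\ \phi(g^na')\,da' .$$
Here $a'$ runs over the points of the flat disk through $a$ whose first $n$ iterates stay $2\delta_0$-close to those of $a$. The function $J_n$ is the Jacobian of $g^n$ along the disk, and $\chi_0$ is a symmetric bump function at scale $\delta_0$.

The operator $P_n^u$ is self-adjoint. By bounded distortion, it integrates against bounded densities on disks tangent to the unstable cones. These disks and densities converge exponentially as $n\to\infty$, by the graph transform. So there is a bounded self-adjoint operator $P^u$ with
$$\|P_n^u\phi-P^u\phi\|_\infty\le Ce^{-cn}\|\phi\|_{\rm Lip}.$$
It integrates along unstable plaques. With $\chi_0$ suitably chosen, its density is bounded below on $W^u_{\delta_0}(y)$. Define $P^s_n$ and $P^s$ in the same way from $g^{-1}$.

For dyadic $b$, let $K_b(x,y)$ be $(1-b\,d(x,y))_+$, normalized to have integral one in $y$. Put
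$$\Pi_b=K_{2b}-K_b,\qquad g_*\phi=\phi\circ g^{-1},\qquad T_b=P^s\,\Pi_b\,g_*P^u .$$
With $\beta_1=\big(2(d+1)(r+2)\big)^{-1}$, we claim that for all large $q$,
\begin{equation}\label{trace}
\PP\big\{\|T_b\|_{L^2}>2b^{-\beta_1/20}\big\}\le C_q\,b^{\,d+1-\beta_1q/10}.
\end{equation}

This implies the proposition. Take $b\approx\alpha^{-1/(2d)}$ and write ${\rm Id}=K_b+\sum_{b'\ge b}\Pi_{b'}$. With the required probability, the volume in \eqref{su} is at most
$$C\langle1_{A^+},P^sg_*P^u1_{A^-}\rangle\le Cb^d\alpha^2+Cb^{-\beta_1/20}\alpha\le C\alpha^{1+\beta}.$$

\subsection*{Proof of the claim}
The kernel $\Pi_b$ has Lipschitz norm at most $Cb^{d+1}$. So replacing $P^{u},P^s$ by $P^u_n,P^s_n$, with $n=\lceil C\log b\rceil$, changes $T_b$ by at most $1/b$. Call the new operator $T$.

The trace of $(T^*T)^q$ is an integral over loops made of $q$ blocks
$$y_i,\ y_i',\ y_i'',\ x_i,\ x_i',\ x_i''.$$
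In each block the three $y$'s are joined by two steps of $P^u_n$, and the three $x$'s by two steps of $P^s_n$. The other links carry the factors $\Pi_b(x_i,gy_i'')$ and $\Pi_b(x_{i-1}'',gy_i)$.

As integration variables we take $y_i$, $x_i$, the charts and the flat displacements $a'-a$. None of them depends on $g$. The integrand depends on $g$ only through its $1$-jets at a list of $O(qn)$ points. This list consists of $y_i$, $y_i''$, the first $n$ preimages of the $y$'s, and the iterates $0,\dots,n-1$ of the $x$'s.

Let $2^{-j}\approx b^{-\beta_1}$. Call $i$ \emph{free} if no other entry of the list lies within $C2^{-j}$ of $y_i$. For each $i$, select a ball of radius $2^{-j}$ whose quarter contains $\pi(y_i)$. Resampling the balls of the free indices changes neither the set of free indices nor any factor, except the factors $\Pi_b(x_{i-1}'',gy_i)$ with $i$ free.

The corresponding points $gy_i$ are conditionally independent. Their densities have Lipschitz norm at most $Ca_j^{-d-1}\le Cb^{1/2}$. Since $\Pi_b(x,\cdot)$ has zero mean and lives at scale $1/b$, each of these factors has conditional mean $O(b^{-1/2})$. After they are replaced by this bound, the loop falls into chains of integrable kernels. So the loops with at least $q/2$ free indices contribute at most $C_qb^{-q/4}$ to the expected trace.

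For the other loops take absolute values, and bound the factor $\Pi_b(x_q'',gy_1)$ by $Cb^d$. What remains is a chain that can be integrated in either direction, because $P^u_n$ and $P^s_n$ are self-adjoint. Let $i>1$ be an index that is not free. There are two possibilities.
\begin{itemize}
\item The point $y_i$ is close to an entry coming from $x_{i-1}''$ or from an earlier point of the chain. Integrate forward. Given the earlier points, $x_{i-1}''$ has bounded density on disks in the stable cone, and $y_i$ is within $C/b$ of $g^{-1}x''_{i-1}$. So this event has conditional mass at most $C_qn2^{-j}$. For the iterates of $x_{i-1}''$ itself, this uses the argument of Lemma \ref{rec}.
\item The point $y_i$ is close to one of its own preimages, or to an entry coming from a later point. Integrate backward. Now $y_i$ has bounded density on disks in the unstable cone, and the same bound holds.
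\end{itemize}
One of the two possibilities occurs for at least $q/4-1$ indices. These loops therefore contribute at most $C_qb^d(n2^{-j})^{q/4-1}$. Altogether,
$$\EE\|T\|^{2q}\le\EE\,{\rm tr}(T^*T)^q\le C_q\,b^{\,d+1-\beta_1q/5},$$
and Markov's inequality gives \eqref{trace}. \qed

\end{document}
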